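\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Remark}[Theorem]{Remark}

\def\Z{{\mathbb Z}}
\def\re{{\mathbb R}}
\def\C{{\mathbb C}}
\def\F{{\mathcal F}}
\def\M{\widetilde{M}}
\def\Sq{\mathrm{Sq}}
\def\Id{\mathrm{Id}}

\begin{document}
\title[Ergodic frame flows without pinching]{Ergodic frame flows without pinching}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract} Let $(M,g)$ be a closed negatively curved manifold of dimension $n$. Brin conjectured
that its frame flow is ergodic unless the holonomy is special, and Brin and Gromov proved ergodicity for
odd $n\neq 7$. We prove the conjecture for all non-orientable manifolds of dimension divisible by four.
For orientable manifolds we give conditions on the characteristic classes which force ergodicity.
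No pinching is assumed. In particular, in every dimension $n\geq 3$ there is a closed hyperbolic manifold
on which all negatively curved metrics have ergodic frame flow.
\end{abstract}

\maketitle

\section{Introduction}
Let $(M,g)$ be a closed connected Riemannian manifold of dimension $n\geq 3$ and let $FM$ be a connected
component of its bundle of orthonormal frames. Thus $FM$ consists of the positive frames if $M$ is oriented,
and of all the frames if $M$ is not orientable. The {\it frame flow} $\Phi_t$ moves a frame
$(v,e_2,\dots,e_n)$ by parallel transport along the geodesic with initial velocity $v$.
It preserves a natural smooth measure, and we are interested in its ergodicity when $g$ has negative
sectional curvature. We shall only use that the geodesic flow of $g$ is Anosov, and we call such a $g$ an
{\it Anosov metric}.

A parallel K\"ahler form gives non-constant first integrals of $\Phi_t$, and so does any other reduction of the
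holonomy. M. Brin conjectured that in negative curvature there is no further obstruction: if the holonomy
group is $SO(n)$, then the frame flow is ergodic \cite[Conjecture 2.9]{Br2}. (For non-orientable $M$ the conjecture
refers to the orientation cover, which has the same frame flow.) Brin and M. Gromov \cite{BG} proved ergodicity for all negatively
curved metrics when $n$ is odd and different from $7$. They showed that a non-ergodic frame flow reduces the structure group of
the sphere $S^{n-1}$, and in these dimensions no reduction exists.

In all other dimensions the sphere does have reductions, and the known results impose conditions on the metric.
Ergodicity holds for an open and dense set of negatively curved metrics \cite{Br2}. It was proved for metrics with
pinching close to $1$ by Brin and H. Karcher \cite{BK} and by K. Burns and M. Pollicott \cite{BP}.
M. Ceki\'c, T. Lefeuvre, A. Moroianu and U. Semmelmann \cite{CLMS} lowered the constants substantially by means of the
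twisted Pestov identity, and H. Zhang and S. Zhang \cite{ZZ} have recently reached strict $1/4$-pinching, which
settles a second conjecture of Brin. However, a manifold which carries a negatively curved metric also carries others with arbitrarily
bad pinching. To our knowledge, for $n$ even or $n=7$ there was no such manifold for which the conjecture was known
for all the negatively curved metrics.

Our first result is an analogue of the Brin--Gromov theorem in dimensions divisible by four.

\medskip

\noindent{\bf Theorem A}. {\it Let $M$ be a closed non-orientable manifold of dimension $n\equiv 0 \pmod 4$.
Then every Anosov metric on $M$ has ergodic frame flow. More generally, an Anosov metric on any closed manifold of
dimension $n\equiv 0\pmod 4$ has ergodic frame flow if the universal cover has an orientation reversing isometry.}

\medskip

Thus in these dimensions a non-ergodic frame flow distinguishes an orientation, just as a K\"ahler or a
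quaternion-K\"ahler structure does. The second statement is false for $n\equiv 2\pmod 4$, since complex conjugation reverses
the orientation of a complex hyperbolic space of odd complex dimension.

Our second result concerns orientable manifolds. We write $w_i$ for the Stiefel--Whitney classes of $M$ and
$\bar w_i$ for the dual classes, so that $(\sum w_i)(\sum \bar w_i)=1$.

\medskip

\noindent{\bf Theorem B}. {\it Let $M$ be a closed orientable manifold of dimension $n$. Every Anosov metric on $M$ has
ergodic frame flow in each of the following cases:
\begin{enumerate}
\item $n\equiv 2\pmod 4$ and $w_i\neq 0$ for some odd $i$;
\item $n=2^aq$ with $a\geq 2$ and $q$ odd, and $w_{2^a+1}\neq 0$ or $\bar w_{2^a+1}\neq 0$;
\item $n\equiv 0\pmod 8$ and $w_3\notin w_2\cdot H^1(M,\Z_2)$;
\item $n=7$ and $M$ is not spin;
\item $n=4$, the signature is divisible by $8$, $\chi(M)\equiv 2\pmod 4$ and $H_1(M,\Z)$ has no $2$-torsion.
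\end{enumerate}}

\medskip

For instance, (5) applies to the Davis hyperbolic $4$-manifold. Combining the two theorems with known constructions, we obtain
in every dimension $n\geq 3$ a closed hyperbolic manifold on which all Anosov metrics have ergodic frame flow
(Corollary \ref{cor:examples}).

The proofs start from the reduction used by Brin and Gromov, but we follow it over all the tangent spheres at once.
On the universal cover the reduction is canonical, so it is compatible with the isometries and with the reversal of time.
It therefore descends to the projectivized tangent bundle. For even $n$ this forces a translation symmetry on the polynomial
\[W(t)=t^n+w_1t^{n-1}+\dots+w_n.\]
Namely, $W(t+z)-W(t)$ must be divisible by $zA(z)$, where $A$ is a monic polynomial of positive degree
which does not involve $t$ (Theorem \ref{thm:div}). Theorem A and most of Theorem B are then read off from the coefficients
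of the powers of $t$.

The reversal of time was used in \cite{CLMS} to fix the parity of invariant tensors, and the use of Stiefel--Whitney
classes to obstruct vector fields on projective spaces goes back to E. Stiefel \cite{St}.
Case (4) should be compared with \cite{ZZ}, where spinors are attached to the invariant structure in dimension $7$ in order to
obtain curvature estimates. Case (5) adapts a computation of F. Hirzebruch and H. Hopf \cite{HH}.

We do not prove Brin's conjecture in general. The obstructions obtained here vanish when $M$ is stably parallelizable and $\chi(M)$ is
divisible by four, and for a metric without symmetries on such a manifold a different argument is needed.

\section{The canonical reduction}
\label{sec:red}
From now on $g$ is an Anosov metric. Let $SM$ be the unit sphere bundle. Forgetting $e_2,\dots,e_n$ makes $FM$ a principal bundle over $SM$.
We shall use the following theorem of Brin \cite{Br1}; see also \cite{Lef} and \cite[Section 3]{CLMS}.

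\begin{Theorem} Suppose that $M$ is oriented and that the frame flow is not ergodic. Then there are a proper closed subgroup
$H\subset SO(n-1)$ and a continuous principal $H$-subbundle of $FM\to SM$ which is invariant under $\Phi_t$.
\label{thm:brin}
\end{Theorem}

Let $\M$ be the universal cover and let $\F$ be the space of all orthonormal frames of $\M$. It is a principal
$O(n-1)$-bundle over $S\M$. The {\it flip}
\[\iota(v,e_2,\dots,e_n):=(-v,e_2,\dots,e_n)\]
satisfies $\iota\,\Phi_t=\Phi_{-t}\,\iota$ and commutes with the isometries of $\M$. By a {\it symmetry} we mean an element of the group
$\mathrm{Isom}(\M)\times\{1,\iota\}$. Symmetries commute with the right action of $O(n-1)$, and both actions preserve the natural
Riemannian distance $d$ of $\F$.

\begin{Proposition} Suppose that the frame flow is not ergodic. Then there are a proper closed connected subgroup $K\subset SO(n-1)$
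and a continuous principal $K$-subbundle $Q\subset\F$ with the following property. For every symmetry $\gamma$ there is
$h(\gamma)\in O(n-1)$, normalizing $K$, such that $\gamma Q=Q\,h(\gamma)$.
\label{prop:can}
\end{Proposition}

\begin{proof} Consider the smallest equivalence relation on $\F$ for which $p$ and $p'$ are equivalent whenever they lie on the same orbit,
or $d(\Phi_tp,\Phi_tp')\to 0$ as $t\to+\infty$, or the same holds as $t\to-\infty$.
The equivalence classes $[p]$ are permuted by the symmetries and by the right translations.

We recall the stable holonomies \cite{Br1}. If $p$ lies over $v\in S\M$ and $v'$ is in the local strong stable manifold of $v$,
then exactly one frame over $v'$ is forward asymptotic to $p$, and this frame depends continuously on $(p,v')$.
The same is true for unstable manifolds. By the local product structure of the geodesic flow, through every $p$ there passes
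a continuous local section of $\F\to S\M$ with values in $[p]$. In particular the projection of a class is open.
If the projections of two classes meet, then one class is a right translate of the other and the projections coincide.
Since $S\M$ is connected, every class projects onto $S\M$, and any two classes differ by a right translation.

Fix $p$ and let $\Lambda$ be the group of all $h\in O(n-1)$ with $[p]\,h=[p]$. If $s:U\to[p]$ is a continuous local section,
the part of $[p]$ lying over $U$ is $s(U)\Lambda$. Hence the closure of $[p]$ is a continuous principal $\overline\Lambda$-subbundle.
Let $K$ be the identity component of $\overline\Lambda$. As $n\geq 3$, the space $S\M$ is simply connected, and so a connected
component $Q$ of this closure is a principal $K$-subbundle. The right translates of $Q$ are precisely the components of the closures of the
classes, so they are permuted by the symmetries. If $\gamma Q=Qh$, then comparing the stabilizers of the two sides under the right
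action gives $K=h^{-1}Kh$.

It remains to see that $K\neq SO(n-1)$. We may pass to the orientation cover. The subbundle in Theorem \ref{thm:brin} and its right
translates are the level sets of a continuous flow invariant map $FM\to H\backslash SO(n-1)$. This map is uniformly continuous,
so its lift to the positive frames of $\M$ is constant on each class, and hence on its closure. Therefore $K$ is conjugate to a subgroup of $H$.
\end{proof}

The restriction of $Q$ to a fibre of $S\M$ is a reduction of the tangent bundle of $S^{n-1}$ to $K$. The next theorem
collects what we need about such reductions.

\begin{Theorem} Let $n\geq 3$ and suppose that the structure group of $TS^{n-1}$ reduces to a proper closed connected subgroup
$K\subset SO(n-1)$.
\begin{enumerate}
\item If $n$ is odd, then $n=7$ and $K$ commutes with an orthogonal complex structure on $\re^6$.
\item If $n$ is even and $n\neq 8$, then $K$ acts reducibly on $\re^{n-1}$.
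\end{enumerate}
\label{thm:spheres}
\end{Theorem}

This is derived in \cite[Section 3.3]{CLMS} from the work of P. Leonard \cite{Leo} and of M. \v Cadek and M. Crabb \cite{CC}
(see also \cite[Proposition 3.1]{CLMS2}), with one possible exception: the adjoint representation of $E_7$, for $n=134$.
That exception has been ruled out by L. Mart\'{\i}nez-Sandoval \cite{MS}; see also \cite{ZZ}.
Note that Proposition \ref{prop:can} and part (1) give the Brin--Gromov theorem for Anosov metrics.

\section{Non-ergodic frame flows and Stiefel--Whitney classes}
\label{sec:sw}
Throughout this section we assume that the frame flow is not ergodic. We let $G\subset O(n-1)$ be the closed subgroup generated by $K$ and all
the elements $h(\gamma)$. It normalizes $K$, and the principal $G$-subbundle $Q\,G\subset\F$ is preserved by every symmetry.

\subsection{The projective bundle} Let $\xi\to B$ be either of the following Euclidean vector bundles of rank $n$:
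\begin{itemize}
\item the tangent bundle $TM\to M$;
\item the bundle $(T\M\times\re)/\Z\to(\M\times\re)/\Z$ over the mapping torus of an isometry $\gamma$ of $\M$.
\end{itemize}
Let $P\to B$ be the bundle of lines in $\xi$, let $\lambda\to P$ be the tautological line bundle, and let $N$ be its orthogonal
complement. Put $T:=N\otimes\lambda$. Omitting pull-backs from the notation, we have
\begin{equation}
\xi=N\oplus\lambda,\qquad \xi\otimes\lambda=T\oplus\re.
\label{eq:split}
\end{equation}
The frame bundle of $N$ is the quotient of $\F$ by $\pi_1(M)\times\{1,\iota\}$ in the first case, and of $\F\times\re$ by
$\Z\times\{1,\iota\}$ in the second. In both cases $Q\,G$ descends, and thus {\it the structure group of $N$ reduces to $G$}.

Let $R=\bigoplus_k R^k$ be the ring $H^*(B,\Z_2)$ and let $R^+$ be its ideal of elements of positive degree.
For a real vector bundle $E$ of rank $r$ we set
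\[W_E(z):=z^r+w_1(E)z^{r-1}+\dots+w_r(E).\]
Then $W_{E\oplus E'}=W_EW_{E'}$, and $W_{E\otimes L}(z)=W_E(z+w_1(L))$ for a line bundle $L$. We abbreviate $W:=W_\xi$ and $w_i:=w_i(\xi)$.
By the Leray--Hirsch theorem,
\[H^*(P,\Z_2)=R[t]/(W(t)),\qquad t=w_1(\lambda).\]
In degrees smaller than $n$ we may therefore compute in the polynomial ring $R[t]$. From (\ref{eq:split}) we obtain
\begin{equation}
w(N)=\frac{w(\xi)}{1+t},\qquad W_T(z)=D(t,z):=\frac{W(t+z)-W(t)}{z}\in R[t,z].
\label{eq:classes}
\end{equation}

\subsection{Subbundles of small rank} The following lemma is the main step. Its second half may be seen as a special case of
J. Lannes's theory \cite{La}, but there is a short direct proof.

\begin{Lemma} Let $E\subset T$ be a subbundle of rank $r$ with $2r<n$. Then all the Stiefel--Whitney classes of $E$ belong to $R$.
\label{lemma:small}
\end{Lemma}

\begin{proof} Write $A(t,z):=W_E(z)\in R[t,z]$. This polynomial is homogeneous of degree $r$ and monic in $z$, and it divides $D$.
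Extend the total Steenrod square of $R$ to a ring endomorphism $\Sq$ of $R[t,z]$ by $\Sq\,t=t+t^2$ and $\Sq\,z=z+z^2$.
For a class $x$ of degree one we have $\Sq(z+x)=(z+x)(z+1+x)$. Hence the splitting principle gives
\begin{equation}
\Sq\,A=A(t,z)\,A(t,z+1).
\label{eq:wu}
\end{equation}
A priori this holds in $H^*(P,\Z_2)[z]$. But only cohomology classes of degree at most $2r<n$ occur, so it holds in $R[t,z]$.

We first reduce modulo $R^+$. Over the algebraic closure of $\Z_2$, the reduction of $A$ factors as $\prod_i(z+\alpha_it)$, and
(\ref{eq:wu}) becomes
\[\prod_j\left(z+z^2+\alpha_j(t+t^2)\right)=\prod_j(z+\alpha_jt)(z+1+\alpha_jt).\]
Setting $z=\alpha_it$ we find $j$ such that $\alpha_it+\alpha_i^2t^2=\alpha_j(t+t^2)$. Thus $\alpha_i^2=\alpha_i$.
The value $\alpha_i=1$ is impossible, because $D(t,t)\equiv t^{n-1}\not\equiv 0$ modulo $R^+$. Hence $A\equiv z^r$ modulo $R^+$.

Suppose now that $A$ has degree $m\geq 1$ in $t$, and let $c(z)$ be the coefficient of $t^m$. We have just seen that $c\in R^+[z]$.
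Comparing the coefficients of $t^{2m}$ in (\ref{eq:wu}) we get
\[\Sq\,c=c(z)\,c(z+1).\]
Let $k\geq 1$ be the smallest integer for which the component $c_k\in R^k[z]$ of $c$ is not zero. The component of the left hand side in $R^k[z]$ is
$c_k(z+z^2)\neq 0$, while the right hand side lies in $\bigoplus_{j\geq 2k}R^j[z]$. This contradiction shows that $A\in R[z]$.
\end{proof}

\subsection{A translation symmetry} We can now prove the result announced in the introduction.

\begin{Theorem} Let $n$ be even. There is a monic homogeneous polynomial $A\in R[z]$ of positive degree which divides $D(t,z)$ in $R[t,z]$.
\label{thm:div}
\end{Theorem}

\begin{proof} We distinguish three cases, according to the actions of $G$ and $K$ on $\re^{n-1}$.

\medskip

{\it Case 1: $G$ is reducible.} Then $N$, and hence $T$, is the sum of two non-zero subbundles. The smaller one, say $E$, has rank
less than $n/2$. By Lemma \ref{lemma:small} we may take $A=W_E$.

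\medskip

{\it Case 2: $G$ is irreducible and $K$ is reducible.} Since $K$ is normal in $G$, the sum of all irreducible $K$-submodules of a given
dimension is $G$-invariant. Thus $\re^{n-1}$ is an orthogonal sum of $s\geq 2$ irreducible $K$-modules of the same dimension $\ell$.
As $n-1=s\ell$ is odd, $s\geq 3$. A clutching map $S^{n-2}\to K\subset SO(\ell)^s$ for $TS^{n-1}$ is the pointwise product of $s$ maps, and each of
them can be conjugated into the first factor $SO(\ell)$ by an element of the connected group $SO(n-1)$. Therefore $TS^{n-1}$ reduces to $SO(\ell)$, and $S^{n-1}$ has
$n-1-\ell\geq 2(n-1)/3$ independent vector fields. By the theorem of Adams \cite{Ad}, there are at most $2a+1$ such fields, where $2^a$ is the
largest power of two dividing $n$. It follows that $n=4$ or $n=8$. Then $n-1$ is prime, so $\ell=1$ and $K$ is trivial.

Now $Q$ is a global section of $\F$ and $h$ is a homomorphism. The involution $h(\iota)$ commutes with $G$, so it equals $\pm\Id$.
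If $h(\iota)=\Id$, then $N$ would be trivial on the fibres of $P$, whereas $w_1(N)$ restricts to $t\neq 0$.
Hence $h(\iota)=-\Id$, that is, the vectors $e_i(v)$ of the frame $Q$ are odd in $v$. The sections $e_i(v)\otimes v$ are then invariant under the flip, and the
isometries transform them by constant matrices. Thus $T$ is the pull-back of a flat bundle over $B$.
In particular $D=W_T$ belongs to $R[z]$, and we take $A=D$.

\medskip

{\it Case 3: $K$ is irreducible.} By Theorem \ref{thm:spheres}, $n=8$. Up to conjugacy, the proper closed connected irreducible subgroups of $SO(7)$ are $G_2$ and a
copy of $SO(3)$ contained in $G_2$. Neither has outer automorphisms and both have centralizer $\{\pm\Id\}$ in $O(7)$, so
$G\subset G_2\times\{\pm\Id\}$. The bundle $N\otimes\det N$ then has the simply connected structure group $G_2$. Using (\ref{eq:classes}),
\[0=w_2(N\otimes\det N)=w_2(N)+w_1(N)^2=w_1t+w_1^2+w_2.\]
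Hence $w_1=w_2=0$. The Wu formulas $\Sq^1w_2=w_1w_2+w_3$ and $\Sq^2w_3=w_2w_3+w_1w_4+w_5$ (see \cite{MiS}) give $w_3=w_5=0$. Therefore
\[W(t)=t^8+w_4t^4+w_6t^2+w_7t+w_8\]
and $D=z^7+w_4z^3+w_6z+w_7$. Once more we take $A=D$.
\end{proof}

\begin{Remark}{\rm For the known non-ergodic examples $A$ is easy to identify. On a K\"ahler manifold, $Jv\otimes v$ is a nowhere vanishing section
of $T$ and one may take $A=z$. On a quaternion-K\"ahler manifold one may take $A=W_E$, where $E$ is the rank three bundle spanned by the local
almost complex structures.}
\end{Remark}

Let $D_e(z)$ be the coefficient of $t^e$ in $D$. For $0\leq e<n$ it is given by
\begin{equation}
D_e(z)=\sum_{m=1}^{n-e}\binom{e+m}{m}\,w_{n-e-m}\,z^{m-1}.
\label{eq:coef}
\end{equation}
Since $A$ does not involve $t$, it divides each $D_e$ in $R[z]$. Since $A$ is monic, its non-zero multiples have degree
at least $\deg A$ in $z$. In particular, {\it if $D_e$ does not depend on $z$, then $D_e=0$}.

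\medskip

\noindent{\it Proof of Theorem A.} Suppose that $n\equiv 0\pmod 4$ and that the frame flow is not ergodic. Let $\gamma$ be an isometry of $\M$
and let $\xi$ be the bundle over its mapping torus. By (\ref{eq:coef}),
\begin{equation}
D_{n-2}(z)=\binom{n}{2}z+w_1.
\label{eq:first}
\end{equation}
The binomial coefficient is even, so $w_1(\xi)=0$. This means that $\gamma$ preserves the orientation, which proves the second statement.
The first one follows, because a non-orientable manifold has a deck transformation which reverses the orientation of $\M$. \qed

\section{Proof of Theorem B}
Let $M$ be oriented and suppose that the frame flow of some Anosov metric is not ergodic. We must show that none of the conditions (1)--(5) holds.
We use the notation of Section \ref{sec:sw} with $\xi=TM$, so that $w_1=0$.

\subsection{Even dimensions} Suppose first that $n\equiv 2\pmod 4$. Formula (\ref{eq:first}) is valid for all even $n$ and now reads $D_{n-2}=z$.
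Thus $A=z$ and
\[0=D(t,0)=\sum_{i<n}(n-i)\,w_i\,t^{n-i-1}.\]
All the classes $w_i$ with odd $i$ vanish, so (1) fails.

Next let $n=2^aq$ with $a\geq 2$ and $q$ odd. If $q=1$, the classes in (2) have degree larger than $n$, so we may assume $q\geq 3$.
For $0\leq m<2^{a+1}$ and $x\in\Z$, the parity of $\binom{x}{m}$ depends only on $x$ modulo $2^{a+1}$, because
$(1+u)^{2^{a+1}}=1+u^{2^{a+1}}$ over $\Z_2$. Since $2^a+2<2^{a+1}$, for every integer $e\equiv -2\pmod{2^{a+1}}$ we have
\begin{equation}
\binom{e+m}{m}\equiv\binom{m-2}{m}\equiv
\begin{cases}1&\text{if } m=1,\\ 0&\text{if } 2\leq m\leq 2^a+2\end{cases}\pmod 2.
\label{eq:binom}
\end{equation}
This applies to $e=n-2^a-2$, and (\ref{eq:coef}) gives $D_e=w_{2^a+1}$. Hence $w_{2^a+1}=0$.

For the dual classes we work with Laurent series in $t^{-1}$ with coefficients in $R[z]$. There
$W(t)^{-1}=\sum_i\bar w_i\,t^{-n-i}$, and so
\[\sum_i\bar w_i\,\frac{(t+z)^{-n-i}-t^{-n-i}}{z}=\frac{D(t,z)}{W(t)\,W(t+z)}.\]
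On the right, the coefficient of every power of $t$ is divisible by $A$. On the left, the coefficient of $t^e$ for $e=-n-2^a-2$ is
\[\sum_{m=1}^{2^a+2}\binom{e+m}{m}\,\bar w_{2^a+2-m}\,z^{m-1},\]
which equals $\bar w_{2^a+1}$ by (\ref{eq:binom}). Hence $\bar w_{2^a+1}=0$, and (2) fails.

Finally let $n\equiv 0\pmod 8$. Then (\ref{eq:coef}) gives $D_{n-4}=w_2z+w_3$. If $\deg A\geq 2$, then $w_2=w_3=0$.
Otherwise $A=z+x$ with $x\in H^1(M,\Z_2)$, and $w_3=w_2x$. In both cases (3) fails.

\subsection{Dimension seven} By Theorem \ref{thm:spheres}, $K$ commutes with an orthogonal complex structure $J$ on $\re^6$.
The bundle $TS^6$ has non-zero Euler class, so it has no proper non-zero subbundles and $K$ is irreducible. The commutant of $K$ is
then a division algebra containing $J$. It is not the algebra of quaternions, as $4$ does not divide $6$, so it is spanned by $\Id$ and $J$.

Consequently each $h\in G$ satisfies $hJh^{-1}=\pm J$. A complex linear isometry of $\C^3$ has real determinant $1$ and an antilinear one has
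determinant $-1$, so the sign is $\det h$. Thus $J$ defines an isomorphism $N\cong N\otimes\det N$. As $M$ is oriented,
$\det N=\lambda$, and we conclude that $N\cong T$. On the other hand (\ref{eq:classes}) yields
\[w_4(N)=t^4+w_2t^2+w_3t+w_4,\]
\[w_4(T)=\binom{7}{4}t^4+\binom{5}{2}w_2t^2+\binom{4}{1}w_3t+w_4=t^4+w_4.\]
Therefore $w_2=0$, and (4) fails.

\subsection{Dimension four} Assume that (5) holds. Write $\chi$ for the Euler characteristic and $\tau$ for the signature, and
identify $H^4(M,\Z)$ with $\Z$. The bundle $\Lambda^+$ of self-dual $2$-forms satisfies
\[w_2(\Lambda^+)=w_2,\qquad p_1(\Lambda^+)=2\chi+3\tau.\]
Contraction with a unit vector $v\in T_xM$ identifies $\Lambda^+_x$ with $v^\perp$, isometrically up to a constant factor. By Theorem \ref{thm:brin}, the pull-back of $\Lambda^+$ to $SM$ has a
reduction to a proper closed subgroup $H\subset SO(3)$.

Let $\Delta\subset M$ be a closed disc and trivialize $TM$ and $\Lambda^+$ over it. Over $\Delta$ the reduction is a map
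$\Delta\times S^3\to SO(3)/H$. Principal $H$-bundles over $S^3$ are trivial, so this map lifts to $\psi:\Delta\times S^3\to SO(3)$.
Choose a unit vector field $u$ on $M':=M\setminus\mathrm{int}\,\Delta$. Pulling back the reduction by $u$ gives an $H$-reduction of
$\Lambda^+|_{M'}$. We glue $\Lambda^+|_{M'}$ to $\Delta\times\re^3$ by the map
\[\partial\Delta\to SO(3),\qquad x\mapsto\psi(x,u(x)).\]
The result is an oriented rank three bundle $E\to M$ with $w_2(E)=w_2$, and by construction the $H$-reduction extends over $\Delta$.
By the Poincar\'e--Hopf theorem $u|_{\partial\Delta}$ has degree $\pm\chi$, so the class of the gluing map in $\pi_3(SO(3))=\Z$ is a multiple of $\chi$.
Regluing by a generator of this group changes $p_1$ by $\pm4$. Hence, for some integer $k$,
\begin{equation}
p_1(E)=2\chi+3\tau+4k\chi\equiv 4\pmod 8.
\label{eq:pont}
\end{equation}

The group $H$ is either finite or conjugate to a subgroup of $O(2)$. In the first case $E$ is flat and $p_1(E)=0$, which contradicts (\ref{eq:pont}).
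In the second case $E=L\oplus E'$, where $L$ is a line bundle and $\det E'=L$. Let $\Z_L$ be the integers twisted by $L$ and let
$c\in H^2(M,\Z_L)$ be the Euler class of $E'$. Passing to the double cover defined by $L$ shows that $p_1(E)=c^2$.
Since $H_1(M,\Z)$ has no $2$-torsion, $w_1(L)$ is the reduction of an integral class, and so $w_1(L)^2=\Sq^1w_1(L)=0$.
The reduction of $c$ modulo $2$ is therefore
\[w_2(E')=w_2(E)+w_1(L)^2=w_2.\]

By Poincar\'e duality, the cup product is a unimodular form on $H^2(M,\Z_L)$ modulo torsion. Its signature is that of the double cover minus that
of $M$, namely $2\tau-\tau=\tau$. By Wu's formula, $y^2\equiv c\cdot y\pmod 2$ for all $y\in H^2(M,\Z_L)$, so $c$ is a characteristic element.
The square of a characteristic element of a unimodular form is congruent to the signature modulo $8$. Thus $p_1(E)\equiv\tau\equiv 0\pmod 8$,
which again contradicts (\ref{eq:pont}). This finishes the proof of Theorem B. \qed

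\subsection{Examples} We end by showing that the hypotheses of Theorems A and B are met by negatively curved manifolds.

\begin{Corollary} For every $n\geq 3$ there is a closed hyperbolic $n$-manifold on which all Anosov metrics have ergodic frame flow.
If $n$ is not of the form $2^a$ with $a\geq 3$, there is also a closed orientable negatively curved $n$-manifold with this property.
\label{cor:examples}
\end{Corollary}

\begin{proof} For odd $n\neq 7$ any closed orientable hyperbolic manifold will do, by the Brin--Gromov theorem.
J. Chen \cite{Ch} has constructed closed orientable hyperbolic manifolds with $w_3\neq 0$ in all dimensions $n\geq 5$. They are not spin, so
Theorem B applies to them for $n=7$ as well as for $n\equiv 2\pmod 4$.

For $n=4$ take the Davis manifold \cite{Da}. It is closed, orientable and hyperbolic, hence of signature zero, and it has $\chi=26$ and
$H_1=\Z^{24}$ \cite{RT}. Thus it satisfies (5).

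For $n\equiv 0\pmod 4$, Theorem A applies to every closed non-orientable hyperbolic manifold. These exist in all dimensions $n\geq 2$. For example,
\cite[Theorem 1.2]{Ch} provides a class of closed hyperbolic manifolds, containing a circle, each member of which embeds as a hypersurface of another
member with any prescribed normal line bundle. One starts with the non-trivial line bundle over the circle and uses trivial ones afterwards.

It remains to find orientable examples for $n=2^aq$ with $a\geq 2$ and $q\geq 3$ odd. Let
\[Y:=SU(3)/SO(3)\times(\C\mathbb P^2)^{2^{a-1}-1}\times S^{\,n-2^{a+1}-1}.\]
The first factor is orientable, has dimension $5$ and has $\bar w_3=w_3\neq 0$, while $\bar w_2(\C\mathbb P^2)\neq 0$. Hence $\bar w_j(Y)\neq 0$ for $j=2^a+1$.
By a theorem of P. Ontaneda \cite[Theorem A]{On}, there is a map $f:M\to Y$ of degree one from a closed orientable manifold of negative sectional curvature.
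On any closed manifold $X$, Wu's formula is equivalent to
\[\langle\bar w(X)\,y,[X]\rangle=\langle\Sq^{-1}y,[X]\rangle\qquad\text{for all } y\in H^*(X,\Z_2),\]
where $\Sq^{-1}$ is the inverse of the total square. By naturality,
\[\langle\bar w_j(M)\,f^*y,[M]\rangle=\langle\bar w_j(Y)\,y,[Y]\rangle\]
for all $y\in H^{n-j}(Y,\Z_2)$. Poincar\'e duality on $Y$ now gives $\bar w_j(M)\neq 0$, so $M$ satisfies (2).
\end{proof}

\end{document}
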